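\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\Leb}{\mathcal L}
\newcommand{\PP}{\mathfrak P}
\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Algebraic numbers of large degree]{Metric approximation by algebraic numbers of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11J83, 11J82, 11H06, 28A78}
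\keywords{Approximation by algebraic numbers, Mahler measure, quantitative non-divergence, Hausdorff dimension}

\begin{abstract}
We determine how well almost every number is approximated by algebraic numbers when both the degree and the Mahler measure vary. Let $e^{-\omega(\xi;d,t)}$ be the distance from $\xi$ to the algebraic numbers of degree at most $d$ and Mahler measure at most $e^t$. We prove that for almost every real $\xi$,
\[
\omega(\xi;d,t)=(d+1)t+O\bigl(d\log (2dt)\bigr)\qquad\text{for all } d\ge1,\ t\ge1.
\]
This settles a conjecture of Bugeaud from Waldschmidt's list of open Diophantine problems. We also obtain the complex analogue and the Hausdorff dimension of the associated level sets. The main tool is a non-divergence estimate for lattices of polynomials whose exponent is independent of the degree.
\end{abstract}

\maketitle

\section{Introduction}

The metric theory of approximation by algebraic numbers rests on Sprind\v zuk's solution \cite{Sp} of Mahler's problem. For fixed $d$, almost every real number is approximable by algebraic numbers of degree at most $d$ with exponent $d+1$, and with no larger exponent. Baker and Schmidt \cite{BS} found the Hausdorff dimension of the exceptional sets, and Beresnevich \cite{Ber} proved a Khintchine-type theorem. In this paper the degree is allowed to grow.

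We begin with some notation. Let $\K$ be $\R$ or $\C$, and put $\nu=\dim_\R\K$. The Mahler measure of $P=a\prod_i(X-\gamma_i)$ is $M(P)=|a|\prod_i\max\{1,|\gamma_i|\}$. For an algebraic number $\gamma$, let $M(\gamma)$ be the Mahler measure of its minimal polynomial over $\Z$.

\begin{definition}
For an integer $d\ge1$, a real $t\ge1$ and $\xi\in\K$, put
\[
\A(d,t)=\{\gamma\in\K\cap\overline\Q:\ \deg\gamma\le d,\ \log M(\gamma)\le t\},\qquad
\omega(\xi;d,t)=-\log\min_{\gamma\in\A(d,t)}|\xi-\gamma|.
\]
\end{definition}

For fixed $d$ and almost every real $\xi$, one has $\omega(\xi;d,t)\sim(d+1)t$ as $t\to\infty$; see Bugeaud and Laurent \cite{BL}. Approximations of large degree became important through their use in algebraic independence by Roy and Waldschmidt \cite{RW}. Further approximation theorems valid for every $\xi$ are due to Diaz \cite{Di} and to Laurent and Roy \cite{LR}. An account is given in \cite[Chapter 8]{Bu2}.

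The metric problem was raised by Bugeaud \cite{Bu1}, and we follow its presentation in Waldschmidt's list \cite[\S5.1]{Wa}. For real $\xi$, define
\begin{align*}
\kappa(\xi)&=\sup\{a:\ \text{for some $h_0$, }\ \omega(\xi;d,t)\ge a\,dt\ \text{ for all } d\ge1,\ t\ge h_0d\},\\
\kappa'(\xi)&=\inf\{a:\ \text{for some $d_0,h_0$, }\ \omega(\xi;d,t)\le a\,dt\ \text{ for all } d\ge d_0,\ t\ge h_0d\}.
\end{align*}
Bugeaud proved that these functions are almost everywhere equal to constants $\kappa,\kappa'$ with
\[
\frac1{850}\le\kappa\le\kappa'\le1,
\]
and he conjectured that $\kappa=\kappa'=1$. We know of no improvement of these bounds.

The upper bound comes from counting algebraic numbers. The conjecture asserts that they are spread out as evenly as their number allows. For fixed degree, such statements follow from the non-divergence estimate of Kleinbock and Margulis \cite{KM}. Three difficulties arise when the degree grows.

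\begin{enumerate}
\item \emph{The exponent.} A polynomial of degree $d$ can be below $\eta$ times its maximum on a proportion $\eta^{1/d}$ of an interval. The exponent in the non-divergence estimate therefore tends to zero.
\item \emph{The constant.} The estimate uses a covering theorem once for each dimension of the lattice, so its constant is exponential in $d$.
\item \emph{Transference.} A lower bound $\eta$ for the first minimum of a unimodular lattice of rank $d+1$ bounds the last minimum only by about $\eta^{-d}$. So a metric transcendence measure does not directly yield good approximations.
\end{enumerate}

\begin{remark}
We treat these as follows. Let $H$ be the height of the polynomials considered, and cut the domain into cubes of side about $H^{-\delta d}$, with $\delta$ a small absolute constant. On such a cube, all the polynomials may be replaced by Taylor polynomials of bounded degree. This makes the exponent absolute. A dyadic stopping time makes the constant linear in $d$, and the resulting chains of sublattices control the dual lattice directly.

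The hypothesis of the non-divergence estimate can fail on cubes this small. The main step is to show that it fails for few of them. We prove that at least half of each bad cube lies very close to algebraic numbers of much smaller Mahler measure, and such points form a small set.
\end{remark}

Our main result is the following.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ with the following property. For almost every $\xi\in\K$ there is $C(\xi)$ such that
\[
\left|\omega(\xi;d,t)-\frac{(d+1)t}{\nu}\right|\le Cd\log(2dt)+C(\xi)\qquad\text{for all } d\ge\nu,\ t\ge1.
\]
In particular, $\kappa=\kappa'=1$.
\end{theorem}

Thus $\omega(\xi;d,t)\sim(d+1)t/\nu$ as soon as $t/\log(2d)\to\infty$, whereas the conjecture concerns only $t/d\to\infty$. The error term cannot be replaced by $o(d\log(2dt))$; see Remark~\ref{r:sharp}.

Theorem~\ref{t:main} follows from an estimate at a single scale. By a \emph{base cube} we mean $[0,1]$ if $\K=\R$, and a closed square in $\{|z|\le1,\ \im z>0\}$ with sides parallel to the axes if $\K=\C$.

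\begin{theorem}\label{t:cover}
There is an absolute constant $c>0$ with the following property. Let $\Omega$ be a base cube, $d\ge\nu$ and $H\ge R\ge1$. For every $x\in\Omega$ outside a set of measure $O_\Omega(d^2R^{-c})$, there is an algebraic number $\gamma\in\K$ with
\[
\deg\gamma=d,\qquad M(\gamma)\le RH,\qquad |x-\gamma|\le H^{-(d+1)/\nu}.
\]
\end{theorem}

We also extend the Baker--Schmidt theorem to prescribed sequences of degrees and measures.

\begin{theorem}\label{t:dim}
Let $d_j\ge\nu$ and $t_j\ge1$ satisfy $t_j/\log(2d_j)\to\infty$. For every $\tau\ge1/\nu$,
\[
\hdim\left\{\xi\in\K:\ \limsup_{j\to\infty}\frac{\omega(\xi;d_j,t_j)}{(d_j+1)t_j}=\tau\right\}=\frac1\tau.
\]
\end{theorem}

\subsection{Notation}
Lebesgue measure on $\K$ is denoted by $\Leb$. A cube is a closed interval if $\K=\R$, and a closed square with sides parallel to the axes if $\K=\C$. We write $|P|$ for the Euclidean norm of the coefficient vector of a polynomial $P$. The Mahler measure is multiplicative, is at least the modulus of the leading coefficient, and equals the geometric mean of $|P(z)|$ on the unit circle. It satisfies
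\[
M(P)\le|P|\le2^{\deg P}M(P).
\]
Implied constants are absolute unless a subscript shows a dependence. They never depend on the degree.

\subsection{Organization of the paper}
Section~\ref{s:prelim} contains lemmas on polynomials and the stopping-time argument. Section~\ref{s:cubes} defines good cubes and states the main proposition, whose two parts are proved in Sections~\ref{s:a} and~\ref{s:b}. The theorems are deduced in Section~\ref{s:end}.

\section{Preliminaries}\label{s:prelim}

\subsection{Integer polynomials}
Sharper forms of the first lemma are due to Dubickas and Konyagin \cite{DK}. We include a short proof of the form we need.

\begin{lemma}\label{l:count}
For $n\ge1$ and $T\ge1$, at most $\bigl((n+1)^{13}T\bigr)^{n+1}$ non-zero integer polynomials have degree at most $n$ and Mahler measure at most $T$.
\end{lemma}

\begin{proof}
Put $N=n+1$ and $r=n/N$, and let $Q$ be such a polynomial. Reflect in the unit circle the roots lying outside it, and add roots at $0$ if $\deg Q<n$. This gives $\beta_1,\dots,\beta_n$ in the closed unit disc with $|Q(z)|=M(Q)\prod_i|z-\beta_i|$ for $|z|=1$. For such $z$,
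\[
|z-r\beta_i|^2-r|z-\beta_i|^2=(1-r)(1-r|\beta_i|^2)\ge0.
\]
Round both coordinates of $r\beta_i$ towards zero to get $\beta_i'\in(2N^2)^{-1}\Z[\sqrt{-1}]$. Then $|\beta_i'|\le r$ and $|\beta'_i-r\beta_i|\le N^{-2}$, so $|z-r\beta_i|\le(1+1/N)|z-\beta_i'|$. Hence $W=\prod_i(X-\beta_i')$ satisfies
\[
M(W)=1,\qquad |Q(z)|\le e^{3/2}T|W(z)|\le5T|W(z)|\quad(|z|=1).
\]
There are at most $(4N^2+1)^{2n}\le N^{9n}$ possible $W$.

The difference of two polynomials with the same $W$ has Mahler measure at most $10T$, so its leading coefficient has modulus at most $10T$. Thus, once $W$ and the higher coefficients are fixed, each coefficient of $Q$ takes at most $10T+1\le N^4T$ values. The lemma follows.
\end{proof}

The next lemma uses Mahler's discriminant argument \cite{Ma}. For inequalities of the same kind, see Diaz and Mignotte \cite{DM} and Amoroso \cite{Am}.

\begin{lemma}\label{l:root}
Let $Q\in\Z[X]$ have degree $n\ge1$ and simple roots. Let $|x|\le1$, and suppose that all roots of $Q$ are at distance at least $\rho$ from $x$, where $0<\rho\le1$. Then for every integer $h\ge1$,
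\[
|Q(x)|\ge(2n)^{-2n}M(Q)^{-n/h}\rho^h.
\]
\end{lemma}

\begin{proof}
Number the roots so that $\rho_i=|x-\gamma_i|$ is non-decreasing. Put $u_i=\max\{0,-\log(2n\rho_i)\}$, and let $s$ be the number of positive $u_i$.

Consider the matrix with rows $(1,\gamma_i,\dots,\gamma_i^{n-1})$. For $i\le s$, replace the $i$th row by the divided difference at $\gamma_1,\dots,\gamma_i$. This divides the determinant by $\prod_{l<i\le s}(\gamma_i-\gamma_l)$, whose modulus is at most $\prod_{i\le s}(2\rho_i)^{i-1}$. Each entry of the new $i$th row is a sum of at most $n^{i-1}$ monomials in $\gamma_1,\dots,\gamma_i$, and each monomial has modulus at most $(1+\frac1{2n})^n<2$. Hadamard's inequality gives
\[
1\le|\operatorname{disc}Q|^{1/2}\le(2\sqrt n)^nM(Q)^{n-1}\prod_{i\le s}(2n\rho_i)^{i-1}.
\]
So $\sum_i(i-1)u_i\le n\log(2nM(Q))$, and therefore
\[
\sum_iu_i\le hu_1+\frac nh\log(2nM(Q)).
\]
Since $|Q(x)|\ge\prod_i\rho_i\ge(2n)^{-n}\exp(-\sum_iu_i)$ and $e^{-u_1}\ge\rho$, the lemma follows.
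\end{proof}

For $T\ge2$, let $Z(T)$ be the set of $x\in\K$ with $|x|\le1$ for which some irreducible $Q\in\Z[X]$ satisfies
\[
1\le\deg Q\le T/2,\qquad M(Q)\le T,\qquad |Q(x)|\le T^{-40\deg Q}.
\]

\begin{lemma}\label{l:Z}
We have $\Leb(Z(T))\le1/T$.
\end{lemma}

\begin{proof}
If $Q$ has degree $n$, then $x$ is within $T^{-37n}$ of a root of $Q$, by Lemma~\ref{l:root} with $h=1$. By Lemma~\ref{l:count} there are at most $T^{28n}$ such $Q$. A disc of radius $\rho\le1$ meets $\K$ in measure at most $4\rho$. Hence $\Leb(Z(T))\le\sum_{n\ge1}4nT^{-9n}\le1/T$.
\end{proof}

We also need a crude form of Dirichlet's theorem.

\begin{lemma}\label{l:dir}
Let $|x|\le1$, $n\ge4$ and $B\ge36(n+1)^2$. There is a non-zero $P\in\Z[X]$ of degree at most $n$, with coefficients of modulus at most $B$, such that $|P(x)|\le B^{-n/4}$.
\end{lemma}

\begin{proof}
More than $B^{n+1}$ polynomials of degree at most $n$ have integer coefficients in $[0,B]$. Their values at $x$ lie in a square of side $2(n+1)B$. Cut it into $\lfloor B^{(n+1)/2}\rfloor^2$ equal squares. Two values lie in the same square, and they differ by at most $6(n+1)B^{(1-n)/2}\le B^{1-n/2}\le B^{-n/4}$.
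\end{proof}

\subsection{Marked points}
The following lemma is a version of \cite[Theorem 4.1]{KM}. The induction is that of Kleinbock and Margulis. We use disjoint dyadic cubes in place of a Besicovitch covering, so that the constant is linear in the length of the chains.

Given $D\ge1$, call a continuous function $f:J\to(0,\infty)$ on a cube $J$ \emph{$D$-regular} if
\begin{equation}\label{eq:reg}
\sup_If\le\left(\frac{16\Leb(I)}{\Leb(E)}\right)^D\sup_Ef
\end{equation}
for every cube $I\subset J$ and every measurable $E\subset I$ of positive measure.

\begin{lemma}\label{l:mark}
Let $\PP$ be a countable partially ordered set whose chains have at most $m$ elements. For each $\Delta\in\PP$, let $f_\Delta$ be a $D$-regular function on $J$ with $\sup_Jf_\Delta\ge1$. Put $\Theta=64^D$ and let $0<\eta<1$. Call $x\in J$ \emph{marked} if there is a chain $\mathcal C\subset\PP$, possibly empty, such that
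\begin{enumerate}
\item $f_\Delta(x)\le\Theta$ for all $\Delta\in\mathcal C$;
\item $f_\Gamma(x)\ge\eta$ for all $\Gamma\in\PP$ such that $\mathcal C\cup\{\Gamma\}$ is a chain.
\end{enumerate}
Then the unmarked points have measure at most $16m\eta^{1/D}\Leb(J)$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Call a dyadic subcube $I$ of $J$, possibly $J$ itself, \emph{critical} if $\sup_{I'}f_\Delta<1$ for some $\Delta$ and one of the $2^\nu$ children $I'$ of $I$. If $x$ lies in no critical cube, then $f_\Delta(x)\ge1$ for all $\Delta$ by continuity, and the empty chain marks $x$.

Let $I$ be a maximal critical cube, and fix a corresponding $\Delta$. We have $\sup_If_\Gamma\ge1$ for all $\Gamma$, since otherwise $I\ne J$ and the parent of $I$ would be critical. By \eqref{eq:reg},
\[
\sup_If_\Delta\le\Theta,\qquad \Leb\{x\in I:f_\Delta(x)<\eta\}\le16\eta^{1/D}\Leb(I).
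\]
Let $\PP'$ consist of the elements comparable with $\Delta$ and different from it. Its chains have at most $m-1$ elements. If $x\in I$ is marked for $\PP'$ by $\mathcal C$ and $f_\Delta(x)\ge\eta$, then $x$ is marked for $\PP$ by $\mathcal C\cup\{\Delta\}$. By induction, the unmarked points of $I$ have measure at most $16m\eta^{1/D}\Leb(I)$. The maximal critical cubes have disjoint interiors, so summing over them proves the lemma.
\end{proof}

\section{Lattices of polynomials and good cubes}\label{s:cubes}

\subsection{Parameters}
Fix a base cube $\Omega$. Put $b=1$ if $\K=\R$ and $b=\min_{z\in\Omega}\im z$ if $\K=\C$. Let $d\ge\nu$, and set
\[
N=d+1,\qquad\lambda=10^{-4},\qquad\delta=\lambda^6,\qquad D=8/\delta,\qquad\Theta=64^D.
\]
Until the end of Section~\ref{ss:radius} we assume that
\begin{equation}\label{eq:H}
H\ge H_0N^{1/\lambda^2},
\end{equation}
where $H_0$ is sufficiently large in terms of $\Omega$ alone. Then $6N\le H^{\lambda^2}$, and each factor of size $O_\Omega(N^{10})$ occurring below is at most $H^\lambda$. We use this without comment.

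If $N<1/\delta$, put $\mathcal J=\{\Omega\}$. If $N\ge1/\delta$, let $\mathcal J$ be the subdivision of $\Omega$ into $\lceil H^{\delta N}\rceil^\nu$ equal cubes. In the latter case their side length $\ell$ satisfies
\begin{equation}\label{eq:side}
12NH^{-2\delta N}\le\ell\le H^{-\delta N}.
\end{equation}

\subsection{Covolumes}
Identify the real polynomials of degree at most $d$ with $\R^N$, and the integer ones with $\Z^N$. For $x\in\Omega$ and $y>0$, define the Euclidean norm
\[
\|P\|_{x,y}=H^{-1}\bigl(|P|^2+y^2|P(x)|^2\bigr)^{1/2}.
\]
Let $\Delta\subset\Z^N$ be a sublattice of rank $k$. Write $\Delta_\R$ for its span, $\det\Delta\ge1$ for its covolume with respect to $|\cdot|$, and $f_\Delta(x,y)$ for its covolume with respect to $\|\cdot\|_{x,y}$. The zero lattice has covolume $1$.

Let $E_x:\Delta_\R\to\K$ be the real linear map $P\mapsto P(x)$. Let $s_1\ge\dots\ge s_\nu$ be its singular values, that is, the square roots of the eigenvalues of $E_xE_x^*$. They are at most $\sqrt N$, and
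\begin{equation}\label{eq:cov}
f_\Delta(x,y)=H^{-k}\det\Delta\cdot\det(\mathrm{Id}+y^2E_xE_x^*)^{1/2}=H^{-k}\det\Delta\prod_{i=1}^\nu(1+y^2s_i^2)^{1/2}.
\end{equation}
If $\K=\C$, then
\begin{equation}\label{eq:area}
s_1s_2=\max\bigl\{|\im (P(x)\overline{Q(x)})|:\ P,Q\in\Delta_\R,\ |P|=|Q|=1\bigr\}.
\end{equation}

Put $Y=H^{N/\nu}$, and abbreviate $\|\cdot\|_x=\|\cdot\|_{x,Y}$ and $f_\Delta(x)=f_\Delta(x,Y)$. For $\Delta=\Z^N$, the polynomials $1$ and $X$ show that $\prod_is_i\ge b$. Hence
\begin{equation}\label{eq:full}
f_{\Z^N}(x,y)\ge bH^{-N}y^\nu,\qquad f_{\Z^N}(x)\le N+1.
\end{equation}

\begin{lemma}\label{l:regular}
Every $f_\Delta$ is $D$-regular on every $J\in\mathcal J$.
\end{lemma}

\begin{proof}
Put $r=4/\delta$. Define $\widetilde E_x$ by replacing each power $x^i$ in $E_x$ with its Taylor polynomial of degree less than $r$ at the centre of $J$. If $N<1/\delta$, then $\widetilde E_x=E_x$. Otherwise $N\ell\le H^{-\delta N/2}$, and for $x\in J$ the operator norm of $E_x-\widetilde E_x$ is at most
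\[
\sqrt N\,(N\ell)^r\le\sqrt N\,H^{-2N}\le1/Y.
\]
So each singular value changes by at most $1/Y$, and each factor $(1+Y^2s_i^2)^{1/2}$ changes by a factor of at most $2$.

Let $\tilde f$ be given by \eqref{eq:cov} with $\widetilde E_x$ and $y=Y$. Then $\tilde f/4\le f_\Delta\le4\tilde f$ on $J$. Moreover, $\tilde f^2$ is a polynomial of degree at most $4r=2D$ in the real coordinates of $x$.

The Remez inequality of Brudnyi and Ganzburg \cite{BG} states that $\sup_I|p|\le(4\nu\Leb(I)/\Leb(E))^n\sup_E|p|$ for a real polynomial $p$ of degree at most $n$, a convex body $I\subset\R^\nu$ and a set $E\subset I$ of positive measure. Taking $p=\tilde f^2$ gives
\[
\sup_If_\Delta\le16\left(\frac{8\Leb(I)}{\Leb(E)}\right)^D\sup_Ef_\Delta,
\]
which implies \eqref{eq:reg}.
\end{proof}

\subsection{Good cubes}
Let $\PP$ be the set of primitive sublattices of $\Z^N$ of rank between $1$ and $N-1$, ordered by inclusion.

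\begin{definition}
A cube $J\in\mathcal J$ is \emph{good} if $\sup_Jf_\Delta\ge1$ for all $\Delta\in\PP$. Otherwise it is \emph{bad}, and any $\Delta\in\PP$ with $\sup_Jf_\Delta<1$ is a \emph{witness} for $J$. The \emph{size} of a witness $\Delta$ of rank $k$ is
\[
S=H^{N-k}\det\Delta.
\]
\end{definition}

By \eqref{eq:cov}, a witness satisfies
\begin{equation}\label{eq:wit}
S\ge H,\qquad\det\Delta<H^k,\qquad\prod_{i=1}^\nu s_i<\frac1S\quad\text{throughout }J.
\end{equation}

\begin{lemma}\label{l:small}
If $N<1/\delta$, then $\Omega$ is good.
\end{lemma}

\begin{proof}
There are finitely many such $N$. By compactness, $\sup_{x\in\Omega}|P(x)|\gg_\Omega1$ whenever $|P|=1$. If $\K=\C$ and $P,Q$ are orthonormal, the non-constant function $P/Q$ cannot be real on an open set. By compactness again, $\sup_{x\in\Omega}|\im(P(x)\overline{Q(x)})|\gg_\Omega1$.

Hence $\sup_\Omega\prod_is_i\gg_\Omega1$ for every $\Delta\in\PP$ of rank $k\ge\nu$, and \eqref{eq:cov} gives $\sup_\Omega f_\Delta\gg_\Omega H$. In the remaining case $\nu=2$, $k=1$, we have $N\ge3$ and $\sup_\Omega f_\Delta\gg_\Omega Y/H\ge H^{1/2}$. Since $H\ge H_0$, the lemma follows.
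\end{proof}

\subsection{Main proposition}

\begin{proposition}\label{p:main}
Let $N\ge1/\delta$, and let $J\in\mathcal J$ be a bad cube with a witness of size $S$.
\begin{enumerate}
\item[(a)] If $S\le H^{\lambda N}$, then $J\subset Z(H^{1/640})$.
\item[(b)] If $S>H^{\lambda N}$, then $\Leb\bigl(J\cap Z(H^{\lambda^2})\bigr)\ge\frac12\Leb(J)$.
\end{enumerate}
\end{proposition}

Together with Lemmas~\ref{l:Z} and~\ref{l:small}, this gives, for every $d\ge\nu$,
\begin{equation}\label{eq:bad}
\sum_{J\text{ bad}}\Leb(J)\le H^{-1/640}+2H^{-\lambda^2}\le3H^{-\lambda^2}.
\end{equation}
In the next two sections, $\Delta$ denotes the witness and $k$ its rank.

\section{Proof of Proposition \ref{p:main}(a)}\label{s:a}

Fix $x\in J$. We first find an integer linear form that is close to the real part of a multiple of evaluation at $x$. It vanishes on two auxiliary polynomials and on their multiples, and this forces their greatest common divisor to be small at $x$. Arguments of this type go back to Davenport and Schmidt \cite{DS}.

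\subsection{An integer linear form}
The integer linear forms vanishing on $\Delta$ make up the dual lattice of $\Z^N/\Delta$. For the norm dual to $\|\cdot\|_{x,S}$, its covolume is
\[
\frac{f_\Delta(x,S)}{f_{\Z^N}(x,S)}\le\frac Sb\prod_{i=1}^\nu\left(\frac1S+s_i\right)\le\frac{4\sqrt N}b,
\]
by \eqref{eq:cov}, \eqref{eq:full} and \eqref{eq:wit}. Minkowski's theorem gives a non-zero integer linear form $u$ such that $|u(P)|\le(4N/b)\|P\|_{x,S}$ for all $P\in\R^N$.

The map $P\mapsto H^{-1}(P,SP(x))$ embeds $(\R^N,\|\cdot\|_{x,S})$ isometrically in $\R^N\times\K$. Representing $u$ as an inner product there, we find $v\in\R^N$ and $q\in\K$ with
\begin{equation}\label{eq:u}
u(P)=v\cdot P+\re\bigl(qP(x)\bigr),\qquad|v|\le H^{-3/4},\qquad|q|\le SH^{-3/4}.
\end{equation}
Some $u(X^i)$ is a non-zero integer, so $|q|\ge1-|v|\ge1/2$. Define the integer $m\ge1$ by
\[
H^{m-1}\le2|q|<H^m.
\]
Since $2|q|\le S\le H^{\lambda N}$, we have $m\le\lambda N+1$. Hence $6000m\le d$.

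\subsection{A common divisor}
Apply Lemma~\ref{l:dir} with $(n,B)=(8m,H^{1/2})$ and with $(n,B)=(5120m,H^{1/1280})$. We obtain non-zero $P_1,P_2\in\Z[X]$ with $|P_1(x)|,|P_2(x)|\le H^{-m}$ and
\[
\deg P_1\le8m,\quad|P_1|\le NH^{1/2},\qquad\deg P_2\le5120m,\quad|P_2|\le H^{1/640}.
\]
Whenever $X^iP_j$ has degree at most $d$, \eqref{eq:u} gives
\[
|u(X^iP_j)|\le NH^{-1/4}+\tfrac12<1,
\]
so $u(X^iP_j)=0$.

Let $G\in\Z[X]$ be a primitive greatest common divisor of $P_1$ and $P_2$. It divides both in $\Z[X]$, so
\[
\deg G\le8m,\qquad M(G)\le H^{1/640}.
\]
We can write $G=A_1P_1+A_2P_2$ with $A_j\in\Q[X]$ and $\deg(A_jP_j)\le5128m<d$. Therefore $u(G)=u(XG)=0$.

Put $w=qG(x)$. By \eqref{eq:u}, both $|\re w|$ and $|\re(xw)|$ are at most $|v||G|$. If $\K=\R$, then $w$ is real. If $\K=\C$, then $\im x\ge b$. In either case $|w|\le3|v||G|/b$. It follows that
\[
|G(x)|\le\frac6b\,H^{1-m}\,H^{-3/4}\,2^{8m}H^{1/640}\le H^{-m/2}.
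\]
Thus $G$ is not constant, and $|G(x)|\le H^{-(\deg G)/16}$. Some irreducible factor $Q$ of $G$ then satisfies $|Q(x)|\le H^{-(\deg Q)/16}$. With $T=H^{1/640}$, we have
\[
1\le\deg Q\le d\le T/2,\qquad M(Q)\le T,\qquad|Q(x)|\le T^{-40\deg Q}.
\]
So $x\in Z(T)$, as required.\qed

\section{Proof of Proposition \ref{p:main}(b)}\label{s:b}

\subsection{A polynomial that is small on the whole cube}

\begin{lemma}\label{l:F}
If $S>H^{\lambda N}$, there is a non-zero $F\in\Z[X]$ with
\[
\deg F\le3N,\qquad M(F)\le H^{10},\qquad\sup_{x\in J}|F(x)|\le H^{-\lambda N/2}.
\]
\end{lemma}

\begin{proof}
\noindent{\bf Case 1: $\K=\R$.} By \eqref{eq:wit} and Minkowski's theorem, there is a non-zero $F\in\Delta$ with $|F|\le\sqrt kH\le H^2$. On $J$ we have $|F(x)|\le s_1|F|\le H^{2-\lambda N}$.

\smallskip
\noindent{\bf Case 2: $\K=\C$ and $k=1$.} Let $F$ generate $\Delta$. On $J$ we have $\|F\|_x=f_\Delta(x)<1$, so $|F|<H$ and $|F(x)|<H^{1-N/2}$.

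\smallskip
\noindent{\bf Case 3: $\K=\C$ and $k\ge2$.} The successive minima of $\Delta$ for $|\cdot|$ are at least $1$. By Minkowski's second theorem, their product is at most $k^{k/2}H^k$. So there are linearly independent $P,Q\in\Delta$ with $|P|,|Q|\le kH^2\le H^3$. Put
\[
F=Q\,(P'Q-PQ').
\]
This is a non-zero integer polynomial of degree at most $3N$. On the closed unit disc, $P$ and $Q$ are bounded by $N^{1/2}H^3$ and their derivatives by $N^{3/2}H^3$. Hence $M(F)\le H^{10}$.

Let $g(z)=\im(P(z)\overline{Q(z)})$. It is a real polynomial of degree at most $2d$ in the two real coordinates of $z$. By \eqref{eq:area} and \eqref{eq:wit}, $|g(z)|\le H^6/S$ on $J$. By Markov's inequality for derivatives of polynomials, both partial derivatives of $g$ are bounded by $8d^2\ell^{-1}H^6/S$ on $J$, and so is $\partial g/\partial z$. Direct computation gives the identity
\[
\overline Q\,(P'Q-PQ')=2\sqrt{-1}\left(Q\,\frac{\partial g}{\partial z}-Q'g\right).
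\]
The left side has modulus $|F(z)|$. Using \eqref{eq:side} and $\delta N\ge1$, we obtain
\[
\sup_{z\in J}|F(z)|\le H^{10+2\delta N-\lambda N}\le H^{-\lambda N/2}.\qedhere
\]
\end{proof}

\subsection{Irreducible factors}
Let $F$ be as in Lemma~\ref{l:F}. Put $T=H^{\lambda^2}$ and $\rho=H^{-2\delta N}$. By \eqref{eq:side}, $\rho\le\ell/(12N)$. So the points within distance $\rho$ of a root of $F$ occupy at most half of $J$. It suffices to show that every other point $x\in J$ lies in $Z(T)$.

Suppose that such an $x$ is not in $Z(T)$. Write $F$ as a non-zero integer times a product of irreducible non-constant integer polynomials. Let $Q$ be one of these factors, of degree $n$. Then $n\le3N\le T/2$.
\begin{itemize}
\item If $M(Q)\le T$, then $|Q(x)|>T^{-40n}$, because $x\notin Z(T)$.
\item If $M(Q)>T$, apply Lemma~\ref{l:root} with $h=\lambda^{-2}$. Since $M(Q)^{1/h}\le T^{10}$, it gives $|Q(x)|\ge T^{-12n}\rho^h$.
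\end{itemize}
As $M(F)\le H^{10}$, there are at most $10\lambda^{-2}$ factors of the second kind, counted with multiplicity. Multiplying the estimates and recalling that $\delta=\lambda^6$, we get
\[
|F(x)|\ge T^{-120N}\rho^{10\lambda^{-4}}=H^{-140\lambda^2N}>H^{-\lambda N/2}.
\]
This contradicts Lemma~\ref{l:F}.\qed

\section{Completion of the proofs}\label{s:end}

\subsection{The covering radius}\label{ss:radius}
We use Banaszczyk's transference theorem \cite[Theorem 2.2]{Ban}: in an $N$-dimensional Euclidean space, the covering radius of a lattice times the length of a shortest non-zero vector of its dual is at most $N/2$.

\begin{proposition}\label{p:radius}
Assume \eqref{eq:H}, and let $0<\eta<1$. For every $x\in\Omega$ outside a set of measure at most $3H^{-\lambda^2}+16N\eta^{1/D}$, the covering radius of $\Z^N$ for $\|\cdot\|_x$ is at most $\Theta N^2/\eta$.
\end{proposition}

\begin{proof}
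By Lemma~\ref{l:regular}, we may apply Lemma~\ref{l:mark} on each good cube. In view of \eqref{eq:bad}, every $x$ outside a set of the stated measure is marked by some chain in $\PP$. Fix such an $x$, and add $\{0\}$ and $\Z^N$ to its chain. By \eqref{eq:full}, every member of the extended chain has covolume at most $\Theta N$.

Let $u$ be a non-zero integer linear form. There are consecutive members $\Delta\subset\Delta'$ of the extended chain such that $u$ vanishes on $\Delta$ but not on $\Delta'$. The lattice $\Gamma=\Delta'\cap\ker u$ is primitive, contains $\Delta$, and has corank one in $\Delta'$. It is either zero or an element of $\PP$ comparable with the whole chain. So $f_\Gamma(x)\ge\eta$.

Let $P\in\Delta'$ generate $\Delta'/\Gamma$. Then $|u(P)|\ge1$, while the distance from $P$ to $\Gamma_\R$ is $f_{\Delta'}(x)/f_\Gamma(x)\le\Theta N/\eta$. Thus the dual norm of $u$ is at least $\eta/(\Theta N)$, and the transference theorem completes the proof.
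\end{proof}

\subsection{Proof of Theorem \ref{t:cover}}
Put
\[
c=1/D,\qquad\eta=\frac{64\Theta N^4}{bR},\qquad\mu=\frac{\Theta N^2}\eta.
\]
If $\eta\ge1$ or if \eqref{eq:H} fails, then $R^c\ll_\Omega N$ and the theorem is trivial. Otherwise Proposition~\ref{p:radius} applies, and its exceptional set has measure $O_\Omega(d^2R^{-c})$ because $H\ge R$. Fix $x$ outside this set. As in \cite{DS}, we use Eisenstein's criterion to prescribe the degree.

Let $\Phi=X-x$ if $\K=\R$, and $\Phi=(X-x)(X-\bar x)$ if $\K=\C$. This is a real polynomial of degree $\nu\le d$, with $|\Phi|\le3$ and $|\Phi'(x)|\ge b$. Put $A=16\mu N^2/b=R/4$. Since the covering radius is at most $\mu$, there is
\[
P\in X^d+2+4\Z^N\qquad\text{with}\qquad\|P-AH\Phi\|_x\le4\mu.
\]
The polynomial $P$ has degree $d$, and it is irreducible over $\Q$ by Eisenstein's criterion at $2$. Put $W=P-AH\Phi$. Then
\[
|W|\le4\mu H,\qquad|P(x)|=|W(x)|\le\frac{4\mu H}Y,\qquad M(P)\le|P|\le4AH=RH.
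\]
Also $|W'(y)|\le3N^2|W|\le12\mu HN^2$ whenever $|y|\le1+1/d$.
\begin{itemize}
\item If $\K=\R$, then $P'\ge4\mu HN^2$ on $[x-1/d,x+1/d]$. So $P$ has a real root within $1/(N^2Y)$ of $x$.
\item If $\K=\C$, then $|P'(x)|\ge4\mu HN^2$. Since $P'/P=\sum_i(X-\gamma_i)^{-1}$, some root of $P$ is within $d\,|P(x)/P'(x)|\le1/Y$ of $x$.
\end{itemize}
As $Y=H^{(d+1)/\nu}$, this root has the required properties.\qed

\subsection{Proof of Theorem \ref{t:main}}
The set $\A(d,t)$ contains $0$, and its non-zero part is invariant under $\gamma\mapsto-\gamma$ and $\gamma\mapsto1/\gamma$. Hence $\omega(\pm\xi^{\pm1};d,t)=\omega(\xi;d,t)+O_\xi(1)$ for transcendental $\xi$. It therefore suffices to treat almost all $\xi$ in each of countably many base cubes. Since $\omega$ is non-decreasing in $t$, we may also restrict to integers $t$, at the cost of an error $O(d)$. Fix a base cube $\Omega$ and keep the notation $N=d+1$.

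\smallskip
\noindent{\bf The lower bound.} Put $L=(4/c)\log(2dt)$. If $t\ge2L$, apply Theorem~\ref{t:cover} with $R=e^L$ and $H=e^{t-L}$. It gives $\nu\,\omega(\xi;d,t)\ge N(t-L)$ outside a set of measure $O_\Omega(d^{-2}t^{-4})$. If $t<2L$, we use the trivial bound $\omega(\xi;d,t)\ge0$. By the Borel--Cantelli lemma, almost every $\xi\in\Omega$ satisfies
\[
\nu\,\omega(\xi;d,t)\ge N(t-2L)
\]
for all but finitely many pairs $(d,t)$.

\smallskip
\noindent{\bf The upper bound.} By Lemma~\ref{l:count},
\begin{equation}\label{eq:A}
\#\A(d,t)\le N^{14N}e^{Nt}.
\end{equation}
So the inequality
\[
\nu\,\omega(\xi;d,t)\le Nt+14N\log N+2\log(dt)
\]
fails on a set of measure at most $\pi(dt)^{-2}$. For almost every $\xi$, it holds for all but finitely many pairs $(d,t)$.

\smallskip
For transcendental $\xi$, the finitely many exceptional pairs are absorbed into $C(\xi)$. This proves the estimate. For $\K=\R$ it gives
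\[
\frac{\omega(\xi;d,t)}{dt}=1+\frac1d+O_\xi\left(\frac{\log(2t)}t\right)\qquad(t\ge d\ge1),
\]
and so $\kappa(\xi)=\kappa'(\xi)=1$.\qed

\begin{remark}
For real $\xi$, the lower bound uses real approximants, while the count in \eqref{eq:A} includes the non-real roots. So Theorem~\ref{t:main} is unchanged if complex approximants to real numbers are allowed.
\end{remark}

\begin{remark}\label{r:sharp}
Grizzard and Gunther \cite{GG} proved that for $d\ge3$ and $T\ge1$, the number of algebraic numbers of degree $d$ and Mahler measure at most $T$ differs from $dV_dT^{d+1}/(2\zeta(d+1))$ by at most $3.37\cdot15.01^{d^2}T^d$. Here
\[
V_d=2^{d+1}(d+1)^s\prod_{j=1}^s\frac{(2j)^{d-2j}}{(2j+1)^{d+1-2j}},\qquad s=\left\lfloor\frac{d-1}2\right\rfloor,
\]
is the volume computed by Chern and Vaaler \cite{CV}. The formula shows that $\log V_d=-\frac12d\log d+O(d)$. Take $t=4d^2$, and count the numbers of smaller degree by Lemma~\ref{l:count}. The Borel--Cantelli lemma then gives, for almost every $\xi$ and all large $d$,
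\[
\nu\,\omega(\xi;d,t)\le(d+1)t-\tfrac12d\log d+O(d).
\]
Along these pairs $(d,t)$, the error term in Theorem~\ref{t:main} has the correct order.
\end{remark}

\subsection{Proof of Theorem \ref{t:dim}}
Let $W_\tau$ be the set where the upper limit is at least $\tau$, and let $0<\tau'<\tau$. Let $(d,t)$ run through the distinct pairs $(d_j,\lceil t_j\rceil)$. Every point of $W_\tau$ lies within $e^{-\tau'Nt}$ of $\A(d,t)$ for infinitely many of these pairs. If $s>1/\tau'$, then \eqref{eq:A} and the hypothesis give
\[
\#\A(d,t)\,e^{-s\tau'Nt}\le e^{-(s\tau'-1)Nt/2}
\]
for all but finitely many of them, and the right side is summable. Hence $\hdim W_\tau\le1/\tau$.

For the lower bound we use the mass transference principle of Beresnevich and Velani \cite{BV} in the following form. Let $0<s\le\nu$ and $r_i\to0$. If almost every point of $\R^\nu$ lies in infinitely many of the balls $B(x_i,r_i^{s/\nu})$, then $\limsup B(x_i,r_i)$ has positive Hausdorff measure $\mathcal H^s$. Put
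\[
s=\frac1\tau,\qquad\varepsilon_j=\left(\frac{\log(2d_jt_j)}{t_j}\right)^{1/2},\qquad r_j=\exp\bigl(-\tau(1-\varepsilon_j)(d_j+1)t_j\bigr).
\]
Then $\varepsilon_j\to0$. By Theorem~\ref{t:main}, almost every $\xi$ is at distance less than $r_j^{s/\nu}$ from $\A(d_j,t_j)$ for all large $j$. Apply the principle to the balls $B(\gamma,r_j)$ with $\gamma\in\A(d_j,t_j)$. Their limsup set lies in $W_\tau$, so $\mathcal H^s(W_\tau)>0$.

The level set in the theorem is $W_\tau\setminus\bigcup_{n\ge1}W_{\tau+1/n}$. Each set removed has dimension less than $s$. So the level set has positive $\mathcal H^s$-measure, and its dimension is $1/\tau$.\qed

\end{document}
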